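# Fluctuations of the likelihood ratio for random walk detection in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the likelihood ratio $L_t$ for detecting a random walk hidden in Gaussian noise in an unbounded $d$-dimensional sensor field. Under the null hypothesis, $\log L_t$ is the free energy of a directed polymer. Its mean gives the error exponent, and its fluctuations govern the accuracy of that exponent at a finite horizon. These fluctuations are conjectured to be polynomially smaller than $\sqrt t$, but in dimensions $d\ge2$ the known bound on the variance has been $t/\log t$. For a walk with Gaussian steps we prove the conjecture in every dimension and at every signal-to-noise ratio: the variance is $O(t^{1-\varepsilon})$, with an absolute constant $\varepsilon>0$. For every non-deterministic finite-range walk on $\mathbb Z^d$ we prove the bound $t^{1-c/\log\log t}$. The proof maximizes the variance over boundary conditions, which makes it subadditive in time, and then shows that near equality in this subadditivity is incompatible with the symmetries of the noise.

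**Keywords.** Random walk, hypothesis testing, error exponent, directed polymer, fluctuation exponent, superconcentration.

## I. Introduction

An agent performs a random walk through a field of sensors. Every sensor reports Gaussian noise, and the mean is raised by $\beta$ at the agent's current position. After $t$ steps we must decide whether the agent is present. The optimal test thresholds the likelihood ratio $L_t$, so its performance is determined by the distribution of $\log L_t$ in the absence of the agent.

The mean of this distribution gives the error exponent, and its width limits how well the exponent describes a finite observation interval. On a graph with $N$ nodes the width is of order $\sqrt t$. Indeed, correlating $\log L_t$ with the sum of all measurements gives $\operatorname{Var}\log L_t\ge\beta^2t/N$. In an unbounded network the width is expected to be at most $t^\chi$ with $\chi<1/2$. This is a basic prediction of Kardar–Parisi–Zhang theory, and it is the subject of this paper.

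**Related literature.** Agaskar and Lu [2], and Bajović, Moura and Vukobratović [1], identify the error exponent on a finite graph with a Lyapunov exponent. They bound it by discarding the correlations between paths. On $\mathbb Z^d$, $L_t$ is the normalized partition function of a directed polymer [3], whose phase transition is sharp [4].

A variance bound of order $t$ is due to Kesten [5] for first-passage percolation and to Piza [6] for polymers. Benjamini, Kalai and Schramm [7] gained a logarithm in first-passage percolation. The corresponding bound $t/\log t$ for directed models was obtained by Chatterjee [8], Graham [9], and Alexander and Zygouras [10]. Going further is a long-standing problem; see [11]. The exponent $\chi=1/3$ is known for special models with one space dimension, such as those in [12], [13]. Basu, Sidoravicius and Sly [14] obtain a polynomial gain for rotationally invariant planar first-passage percolation by a multiscale argument. To our knowledge, $t/\log t$ has remained the best general bound for polymers with $d\ge2$.

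**Contributions.** Theorem 6 proves $\chi<1/2$ in every dimension for walks with Gaussian steps. On $\mathbb Z^d$ it replaces the gain $\log t$ by $t^{c/\log\log t}$, with no assumption on the curvature of the limit shape. The lattice bound falls short of a fixed power because of the factor $\log\log t$. The constants are not explicit, and all sensors have the same gain.

The proof compares the largest possible variance at different time scales. If there were no gain between scales, the free energy would be almost a sum of independent contributions from short time intervals. We show that this forces paths to coalesce, and that coalescence contradicts a symmetry of the noise.

Several ingredients are known. We use the Hoeffding–Efron–Stein decomposition [15] and a fractional moment bound of Comets and Vargas [16]. Kahane's inequality [17] serves as a positive temperature substitute for the van den Berg–Kesten inequality [18]. The shear identity for Gaussian steps is used as in [19], [20].

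**Paper organization.** Section II sets up the problem. Section III introduces partition functionals and states the core estimate, Theorem 5. Section IV derives the main result and its consequences. Section V proves Theorem 5, and Section VI concludes. Auxiliary proofs are in the Appendix.

**Notation.** Time intervals $(a,b]$ consist of integers. We write $\|\cdot\|$ for the $L^2$ norm of a random variable and $\mathrm{TV}$ for total variation distance. A cube is a ball for the norm $|\cdot|_\infty$. Unless stated otherwise, probabilities and expectations refer to the null hypothesis. The constant $C$ may change from line to line.

## II. Problem setup

Fix $d\ge1$ and $\beta>0$. The walk $S$ starts at the origin and has i.i.d. steps, with transition kernel $P$. We consider two models.

*Model L (lattice).* The steps lie in $\mathbb Z^d$, are bounded by an integer $\rho$ in $|\cdot|_\infty$, and take at least two values. Given $S$, the observations are independent, with
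$$\mathcal H_0:\ X_k(x)\sim\mathcal N(0,1),\qquad \mathcal H_1:\ X_k(x)\sim\mathcal N(\beta 1_{\{S_k=x\}},1).$$

*Model G (Gaussian steps).* The steps are standard Gaussian vectors in $\mathbb R^d$. At each time we observe an independent white noise on $\mathbb R^d$, to which $\beta\psi(\cdot-S_k)$ is added under $\mathcal H_1$. Here $\psi\ge0$ is smooth, has unit $L^2$ norm, and is supported in the ball of radius $1/2$. Let $X_k(x)$ be the observation integrated against $\psi(\cdot-x)$.

In both models, under $\mathcal H_0$, the $X_k$ are independent stationary Gaussian fields of unit variance. Their covariance is nonnegative and vanishes at Euclidean distance at least $1$. We say that two paths *meet* at time $k$ if their distance at that time is less than $1$. On the lattice this means that they occupy the same site. The likelihood ratio is
$$L_t=e^{-t\beta^2/2}Z_t,\qquad Z_t=\mathbb E_S\exp\Big(\beta\sum_{k=1}^tX_k(S_k)\Big).$$

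**Error exponent.** In Model L, the sequence $\mathbb E\log Z_t$ is nonnegative and superadditive, by Jensen's inequality. Set
$$f=\lim_t\frac{\mathbb E\log Z_t}{t}=\sup_t\frac{\mathbb E\log Z_t}{t},\qquad \zeta=\frac{\beta^2}{2}-f.$$
For $0<\theta\le1$ we have, as in [16],
$$0\le tf-\mathbb E\log Z_t\le\frac1\theta\Big(d\log(2\rho t+1)+\log\mathbb Ee^{\theta(\log Z_t-\mathbb E\log Z_t)}\Big).\tag{1}$$
To see this, split $Z_{jt}$ according to the positions at multiples of $t$. The inequality $(\sum a_i)^\theta\le\sum a_i^\theta$ gives $\mathbb EZ_{jt}^\theta\le((2\rho t+1)^d\,\mathbb EZ_t^\theta)^j$. Apply Jensen's inequality and let $j\to\infty$.

## III. Partition functionals

We embed $\log Z_t$ in a family that is stable under conditioning.

**Definition 1.** A *partition functional* on $I=(a,b]$ is a random variable
$$F=\log\int\exp\Big(\beta\sum_{k\in I}X_k(\gamma_k)\Big)Q(d\gamma),\qquad Q(d\gamma)=A(d\gamma_a)\prod_{k\in I}P(\gamma_{k-1},d\gamma_k)\,B(\gamma_b).$$
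Here the measure $A$ and the function $B\ge0$ are deterministic, and $Q$ is finite and nonzero. Normalizing the integrand gives the *Gibbs measure* $\mu$ on paths.

For a subinterval $R\subset I$, let $\mathbb E_R$ integrate out the noise at times in $R$, and put $D_RF=F-\mathbb E_RF$. Given the noise outside $R$, the variable $F$ is a partition functional on $R$, with boundary conditions that we denote by $A_R,B_R$. Its Gibbs measure is the corresponding marginal of $\mu$.

Since $F$ is $\beta\sqrt{|I|}$-Lipschitz in the underlying white noise, Gaussian concentration gives
$$\operatorname{Var}F\le\beta^2|I|,\qquad\log\mathbb Ee^{\theta(F-\mathbb EF)}\le\theta^2\beta^2|I|/2.\tag{2}$$

**Admissible functionals.** In Model G we call every partition functional *admissible*.

In Model L, boundary conditions can force the walk along a single path, which gives equality in (2). We exclude this as follows. Fix a large horizon $t$ and put
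$$\Delta=t^{0.55},\qquad \kappa_m=10\Delta\log_2(2t/m).$$
A functional on an interval of length $m\le t$ is *admissible* if $A$ is supported in a cube of radius $\rho(t-m)$, $B$ is supported in the concentric cube of radius $\rho t$, and
$$\kappa(F):=\log\max A+\log\max B+fm-\mathbb EF\le\kappa_m.$$
We always set $B$ to zero at unreachable sites. By (1) and (2) with $\theta=t^{-1/2}$, the functional $\log Z_t$ is admissible for large $t$.

We write $G_R(y,z)$ for the point-to-point functional on $R$, given by $A=\delta_y$ and $B=1_{\{z\}}$. Only pairs joined by a path are considered. Note that $\mathbb EG_R(y,z)\le f|R|$.

The next three lemmas are proved in Appendix A. In Model L they assume that $t$ is sufficiently large.

**Lemma 2.** *In Model L, let $F$ be admissible on $I$, and let $R=(a,b]\subset I$ satisfy $|R|\le|I|/2$. With probability at least $1-\exp(-t^{0.09})$:*

1. *the conditional functional on $R$ is admissible;*
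2. *the paths for which the functional $G_R(\gamma_a,\gamma_b)$ is not admissible have $\mu$-measure at most $e^{-\Delta}$.*

Taking suprema over admissible functionals on intervals of length $m$, define
$$v(m)=\sup\operatorname{Var}F,\qquad\Lambda_m(\theta)=\sup\log\mathbb Ee^{\theta(F-\mathbb EF)}.$$
Put $\delta=0$ in Model G and $\delta=t^{-2}$ in Model L.

**Lemma 3.** *Let $F$ be admissible on $I$, and partition $I$ into intervals $R$ of length at most $|I|/2$. In Model L assume that $\theta^2\beta^2|I|\le t^{0.08}$. Then*
$$\|D_RF\|^2\le v(|R|)+\delta,\qquad\mathbb Ee^{\theta D_RF}\le e^{\Lambda_{|R|}(\theta)}+\delta,$$
$$\log\mathbb Ee^{\theta(F-\mathbb EF)}\le\sum_R\Lambda_{|R|}(\theta)+\delta.$$

### A. The variance bound for partition functionals

Let $m_0=1$ in Model G. In Model L let $m_0$ be the power of two in $(t^{0.7}/2,t^{0.7}]$. A *scale* is a power of two $m\ge m_0$, with $m\le t$ in Model L. For $0<\varepsilon\le1/10$ define
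$$\sigma(m)^2=2\max(\beta^2,1)\,m\,(m/m_0)^{-\varepsilon}.$$

**Lemma 4.** *There are absolute constants $u_0,C_0>0$ with the following property. If $m$ is a scale and $v(m')\le\sigma(m')^2$ at all scales $m'\le m$, then*
$$\Lambda_m(u/\sigma(m))\le u^2/2+C_0|u|^3\qquad\text{for }|u|\le u_0.$$

The following theorem is the core of the paper. Section V is devoted to its proof.

**Theorem 5.** *The bound $v(m)\le\sigma(m)^2$ holds at every scale:*

1. *in Model G, with an absolute constant $\varepsilon>0$;*
2. *in Model L, for large $t$, with $\varepsilon=c/\log\log t$, where $c>0$ depends only on $P$ and $\beta$.*

## IV. Upper bound on the fluctuations

**Theorem 6.** *For every $d\ge1$, every $\beta>0$ and all sufficiently large $t$,*
$$\mathbb E\exp\big(|\log L_t-\mathbb E\log L_t|/s_t\big)\le6,$$
*where*
$$s_t=t^{1/2-\varepsilon_0}\ \text{ in Model G},\qquad s_t=t^{1/2-c_0/\log\log t}\ \text{ in Model L}.$$
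*Here $\varepsilon_0>0$ is absolute, and $c_0>0$ depends only on $P$ and $\beta$. In particular, $\operatorname{Var}\log L_t\le12s_t^2$.*

### A. Interpretations and consequences

Let $P^\alpha_{\mathrm{miss},t}$ be the smallest probability of a miss among tests with false alarm probability at most $\alpha$. Let $\zeta_M$ be the error exponent of Model L on the torus $(\mathbb Z/M\mathbb Z)^d$, a finite network of the kind studied in [1], [2].

**Corollary 7.**

1. *In Model L, for fixed $\alpha\in(0,1)$, we have $-\log P^\alpha_{\mathrm{miss},t}=t\zeta+O(s_t\log t)$.*
2. *For some $c>0$ and all large $M$, we have $|\zeta_M-\zeta|\le M^{-1/2-c/\log\log M}$.*
3. *In Model G, a path drawn from the Gibbs measure of $\log Z_t$ satisfies $|\gamma_t|=O(t^{3/4-\varepsilon_0/2})$ in probability.*

Part 1 shows that the usual $\sqrt t$ correction to Stein's lemma is absent. Part 3 lowers the upper bound $3/4$ on the wandering exponent [19].

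*Proof.* By Theorem 6 and (1) with $\theta=1/s_t$, we have $|\log L_t+t\zeta|\le x:=Cs_t\log t$ with probability tending to one. The test with threshold $e^{-t\zeta+x}$ therefore has vanishing false alarm probability. Its miss probability is at most that threshold. Conversely, any test of level $\alpha$ has miss probability at least $(1-\alpha-o(1))e^{-t\zeta-x}$. This proves part 1.

Inequality (1) also holds on the torus. For $t=\lfloor(M-1)/(2\rho)\rfloor$, the law of $Z_t$ is the same on the torus and on $\mathbb Z^d$. Hence $|\zeta_M-\zeta|\le Cs_t(\log t)/t$, which gives part 2. Part 3 is proved in Appendix B. ∎

### B. Proof of Theorem 6

Take $\varepsilon$ from Theorem 5, and let $m$ be the power of two in $(t^{0.9}/2,t^{0.9}]$. Partition $(0,t]$ into intervals of length $m$ and at most one shorter interval. Set
$$s^2=(t/m)\sigma(m)^2\le Ct^{1-\varepsilon/5}.$$
Apply Lemma 3 with $\theta=\pm1/s$. Use Lemma 4 with $|u|=\sqrt{m/t}$ on the full intervals, and (2) on the shorter one. This gives
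$$\log\mathbb Ee^{\pm(\log Z_t-\mathbb E\log Z_t)/s}\le\frac12+C_0\sqrt{\frac mt}+\frac{\beta^2m}{2s^2}+\delta\le1$$
for large $t$. Since $2e<6$, the theorem follows for small enough $\varepsilon_0$ and $c_0$. ∎

## V. Proof of the variance bound for partition functionals

Suppose that Theorem 5 fails. Then it is violated along a sequence of instances with $\varepsilon\to0$. In Model G, the parameters $d,\beta,\psi$ may vary along the sequence. In Model L, $P$ and $\beta$ are fixed, $t\to\infty$, and $\varepsilon\log\log t\to0$. All limits below refer to this sequence.

Let $n$ be the smallest scale at which the bound fails. Choose an admissible $F$ on $(0,n]$ with
$$\operatorname{Var}F>\sigma(n)^2.\tag{3}$$
Lemma 4 applies at all smaller scales. By (2), we have $(n/m_0)^\varepsilon>2$.

Let $K$ be the least power of two exceeding $1/\varepsilon$ in Model G, or exceeding $\log^5t$ in Model L. Then $K\to\infty$ and $K^\varepsilon\to1$, so eventually $n/K^4\ge m_0$. Partition $(0,n]$ in three nested ways, into

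- *windows* of length $r=n/K$;
- *blocks* of length $m=n/K^2$;
- *cells* of length $m'=n/K^3$.

We have $\sigma(m')\to\infty$, and $K^j\sigma(n/K^j)^2=(1+o(1))\sigma(n)^2$ for $j\le3$.

### A. The functional is almost additive

**Lemma 8.** *There are centered variables $g_R$, indexed by the blocks and depending only on the noise in $R$, with the following properties.*

1. *$\|F-\mathbb EF-\sum_Rg_R\|=o(\sigma(n))$, and $\max_R\|g_R\|\le(1+o(1))\sigma(m)$.*
2. *The average over all blocks of*
$$e_R:=\frac{\|D_RF-g_R\|^2+\big|\|g_R\|^2-\sigma(m)^2\big|}{\sigma(m)^2}$$
*tends to zero.*
3. *For every fixed real $s$, uniformly in $R$,*
$$\log\mathbb Ee^{sg_R/\sigma(m)}=\frac{s^2\|g_R\|^2}{2\sigma(m)^2}+o(1),\qquad\mathbb Ee^{sD_RF/\sigma(m)}=O(1).$$

*Proof.* Let $F-\mathbb EF=\sum_TF_T$ be the Hoeffding decomposition [15] over nonempty sets $T$ of cells. Its terms are orthogonal, $F_T$ depends only on the noise in $T$, and $D_UF=\sum_{T\ni U}F_T$ for every cell $U$. By Lemma 3,
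$$\sum_T|T|\,\|F_T\|^2=\sum_U\|D_UF\|^2\le K^3(\sigma(m')^2+\delta)=(1+o(1))\sigma(n)^2.$$
Subtracting (3), and using $|T|\le2(|T|-1)$ for $|T|\ge2$, gives
$$\sum_{|T|\ge2}|T|\,\|F_T\|^2=o(\sigma(n)^2).\tag{4}$$

Set $g_R=\sum_{U\subset R}F_{\{U\}}$. Part 1 follows from (4) and the bound $\|F_{\{U\}}\|^2\le\sigma(m')^2+\delta$.

The sum $\sum_R\|D_RF-g_R\|^2$ is at most the left side of (4). Also, by (3) and part 1, the average of $\|g_R\|^2/\sigma(m)^2$ tends to $1$, while each term is at most $1+o(1)$. This proves part 2.

The variable $F_{\{U\}}$ is a conditional expectation of $D_UF$. Lemmas 3 and 4 therefore give $\mathbb E\exp(u_0|F_{\{U\}}|/\sigma(m'))\le C$. Expand the log-Laplace transforms of the $K$ independent terms of $g_R$ to second order. The total remainder is $O(K(\sigma(m')/\sigma(m))^3)=o(1)$, which proves the first claim of part 3. The second follows from Lemmas 3 and 4, because
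$$\Lambda_m(s/\sigma(m))\le K\Lambda_{m'}(s/\sigma(m))+\delta=O(1).\qquad∎$$

### B. Correlated functionals have meeting paths

We use Kahane's inequality [17] in the following form. Let $U,V$ be centered Gaussian fields on a finite measure space, with the same constant variance. If the covariance of $U$ is everywhere at least that of $V$, then
$$\mathbb E\Big(\int e^U\Big)^\theta\le\mathbb E\Big(\int e^V\Big)^\theta,\qquad0<\theta\le1.\tag{5}$$
The statement for finite sums extends to integrals by approximating the measure with independent samples.

Let $J$ be a union of blocks. Let $X'$ have the law of $X$, with the pairs $(X_k,X'_k)$ independent over $k$. Suppose that $X'_k=X_k(\cdot+\phi_k)$ for $k\in J$, where $\phi$ is deterministic. A prime on $F$, $\mu$ or $g_R$ denotes evaluation at $X'$.

**Lemma 9.** *Suppose that the number of blocks in $J$ tends to infinity, and that the average over these blocks of*
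$$e_R+\|g_R-g_R'\|^2/\sigma(m)^2\tag{6}$$
*tends to zero. Sample $(\gamma,\gamma')$ from $\mu\otimes\mu'$. Then $\gamma$ and $\gamma'+\phi$ meet in $J$ with probability tending to one.*

*Proof.* Let $q$ be the $\mu\otimes\mu'$-probability of no meeting in $J$. Let $q_R\ge q$ be the same quantity for a block $R\subset J$. Fix $s>0$ and put $\theta=s/\sigma(m)$, which is eventually at most $1$.

Condition on both noises outside $R$. On the pairs of paths that do not meet in $R$, define
$$U=\beta\sum_{k\in R}\big(X_k(\gamma_k)+X_k(\gamma'_k+\phi_k)\big).$$
Define $V$ in the same way, with independent noise in the second summand. Both fields have variance $2\beta^2m$, and $U$ has the larger covariance. Apply (5), and then drop the restriction on the paths on the right side. We obtain
$$\mathbb E_R\big[e^{\theta(F+F')}q_R^\theta\big]\le\mathbb E_Re^{\theta F}\;\mathbb E_Re^{\theta F'}.$$
Since $q\le q_R^\theta$, it follows that
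$$\mathbb E\big[e^{\theta(D_RF+D_RF')}q\big]\le\mathbb E\big[\mathbb E_Re^{\theta D_RF}\;\mathbb E_Re^{\theta D_RF'}\big].\tag{7}$$

Discard a vanishing fraction of the blocks, so that (6) tends to zero uniformly on the rest. On these blocks, $\theta(D_RF-g_R)$ and $\theta(D_RF'-g_R)$ tend to zero in $L^2$. By part 3 of Lemma 8, all the exponential moments involved are bounded. We may therefore replace both variables by $g_R$ in (7), which gives, uniformly in $R$,
$$\mathbb E[e^{2\theta g_R}q]\le e^{s^2}+o(1).$$

The variables $e^{2\theta g_R}$ are independent, with bounded variances and with means $e^{2s^2}+o(1)$. Their average therefore converges to $e^{2s^2}$ in $L^2$. Averaging the last inequality over $R$ gives $\limsup\mathbb Eq\le e^{-s^2}$. Since $s$ is arbitrary, $\mathbb Eq\to0$. ∎

### C. Gaussian steps

Let $\phi$ be a deterministic path with $\phi_0=\phi_n=0$. A superscript $\phi$ denotes evaluation at the noise $X_k(\cdot+\phi_k)$, which has the law of $X$. Write $\nabla\phi_k=\phi_k-\phi_{k-1}$ and $\mathcal E(\phi)=\sum_k|\nabla\phi_k|^2$. The substitution $\gamma\mapsto\gamma+\phi$ gives the shear identity
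$$F^\phi-F=\log\int\exp\Big(\sum_k\nabla\gamma_k\cdot\nabla\phi_k\Big)d\mu-\frac{\mathcal E(\phi)}2.\tag{8}$$
By the Cauchy–Schwarz inequality,
$$F^\phi+F^{-\phi}-2F\ge-\mathcal E(\phi).\tag{9}$$
The identity also bounds the wandering of the path; see Appendix B.

**Lemma 10.** *There is an absolute constant $C\ge1$ with the following property. With probability at least $3/4$, the first coordinate of $\gamma\sim\mu$ stays within $W=C\sqrt{n\sigma(n)}$ of an affine function of time.*

Let $\phi$ be the tent of height $H=20W$ on $[0,n]$, in the first coordinate direction. Then $\mathcal E(\phi)=4H^2/n=O(\sigma(n))$.

By Lemma 8, the left side of (9) equals $\sum_R\xi_R+o(\sigma(n))$ in $L^2$, where $\xi_R=g_R^\phi+g_R^{-\phi}-2g_R$. The $\xi_R$ are independent and centered, with fourth moments $O(\sigma(m)^4)$. Along any subsequence on which $\sum_R\|\xi_R\|^2/\sigma(n)^2$ converges, Lyapunov's theorem shows that $\sum_R\xi_R/\sigma(n)$ has a Gaussian limit with that variance. By (9) this limit is bounded below, so its variance is zero. Hence $\sum_R\|\xi_R\|^2=o(\sigma(n)^2)$.

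The variables $g_R$, $g_R^\phi$ and $g_R^{-\phi}$ have equal norms. Therefore
$$\sum_R\big(\|g_R^\phi-g_R\|^2+\|g_R^{-\phi}-g_R\|^2\big)=-2\sum_R\mathbb E[g_R\xi_R]=o(\sigma(n)^2).$$
Lemma 9 now applies to each of the intervals $(0,n/8]$, $(n/2,5n/8]$ and $(7n/8,n]$. With probability tending to one, $\gamma$ and $\gamma'+\phi$ meet at times $k_1,k_2,k_3$ in these intervals.

With probability at least $1/2$, both $\gamma$ and $\gamma'$ satisfy the conclusion of Lemma 10. So some affine function is within $2W+1\le3W$ of the tent at all three times. The tent is at most $H/4$ at $k_1$ and $k_3$, and at least $3H/4$ at $k_2$. This forces $H/2\le6W$, contradicting $H=20W$. Part 1 of Theorem 5 is proved. ∎

### D. Lattice walks

The lattice has no shear symmetry, and we use a space-time reflection instead.

Let $\nu_k$ be the law of $\gamma_k$ under $\mathbb E\mu$. Admissibility prevents the path from being deterministic; the proof is in Appendix B.

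**Lemma 11.** *There is $c_1\in(0,1/4)$, depending only on $P$ and $\beta$, such that eventually $\max_y\nu_k(y)<1-c_1$ for at least $c_1n$ times $k$.*

Let $w(k)$ be the least radius of a lattice cube with $\nu_k$-mass at least $1-c_1$. At the times in Lemma 11, $w(k)\ge1$.

**Step 1: choice of times.** Let $\bar e$ be the average of the $e_R$, and put $\eta=\max(\bar e^{1/3},K^{-1/2})$. Call a time *good* if

- the average of $e_R$ over its window is at most $\eta^2$, and
- its window contains at least $\eta K$ whole blocks on each side of it.

All but $o(n)$ times are good. For a good time, the average of $e_R$ over the blocks of its window on either side is at most $\eta$.

Choose good times $k_1<k_2<k_3<k_4$, at mutual distances at least $c_1n/10$, with $w(k_i)\ge1$. Passing to a subsequence, we may assume that $w(k_2)-w(k_3)$ has a fixed sign. If $w(k_2)\ge w(k_3)$, set $(k,j,l)=(k_2,k_3,k_4)$. Then
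$$k<j<l,\qquad w(k)\ge w(j)\ge1.$$
In the other case we use $(k_1,k_2,k_3)$, and exchange the roles of the two endpoints in what follows.

**Step 2: positions are determined locally.** Suppose that two Gibbs measures have the same noise on an interval containing $k$. If two paths meet in this interval on both sides of $k$, exchange their segments between their first and last meetings in the interval. This involution preserves the product measure and exchanges the positions at time $k$.

Let $X,\tilde X,\hat X$ be independent noises. Let $X^\circ$ agree with $\tilde X$ on the window of $k$, with $\hat X$ on the window of $l$, and with $X$ elsewhere. Sample three paths from $\mu^\circ\otimes\tilde\mu\otimes\hat\mu$.

Apply Lemma 9 with $\phi=0$. With probability tending to one, the first path meets the second on both sides of $k$, and meets the third on both sides of $l$, within the respective windows. Performing both exchanges gives
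$$\mathbb E\,\mathrm{TV}\big(\mu^\circ_{k,l},\ \tilde\mu_k\otimes\hat\mu_l\big)\to0,$$
where subscripts denote marginals.

Sample $(y,z)$ from $\tilde\mu_k\otimes\hat\mu_l$. This pair has law $\nu_k\otimes\nu_l$ and is independent of $X$. There are only $O(t^{2d})$ possible pairs. Hence, with probability tending to one,
$$\mu^\circ_{k,l}(y,z)\ge\tfrac12\tilde\mu_k(y)\hat\mu_l(z)\ge t^{-3d}.\tag{10}$$

**Step 3: pinning the path is cheap.** Cut the two windows at $k$ and $l$. Using binary expansion, partition each of the four parts into intervals whose lengths are distinct scales, and at most one interval shorter than $m_0$.

Consider a piece $R$ whose length is a scale. By Lemma 4 and a union bound over polynomially many pairs of sites, all admissible functionals $G_R(\cdot,\cdot)$ are within $\sigma(|R|)\log^2t$ of their means. On the short pieces, (2) gives the bound $\sigma(m_0)\log^2t$ for all pairs. These bounds hold for both $X$ and $X^\circ$ with probability tending to one, and their sum is at most $C\sigma(r)\log^2t$.

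By part 2 of Lemma 2, paths that use an inadmissible pair on some long piece have mass at most $e^{-\Delta/2}$ under both Gibbs measures. For the remaining paths, compare the two total weights with the positions at all cut times held fixed. With probability tending to one, for all $y,z$,
$$\mu^\circ_{k,l}(y,z)\le e^{C\sigma(r)\log^2t}\mu_{k,l}(y,z)+e^{-\Delta/2}.\tag{11}$$

Since $K\ge\log^5t$, we have $\sigma(r)\log^2t=o(\sigma(n))$. This is the only step that requires $K$ to be as large as a power of $\log t$. By (10) and (11),
$$-\log\mu_{k,l}(y,z)=o(\sigma(n))\quad\text{in probability}.\tag{12}$$

Let $y'$ be an independent sample from $\nu_k$. By the definition of $w$, we have $|y-y'|_\infty\ge w(k)$ with probability at least $c_1$. By Fubini's theorem, we can therefore fix *deterministic* $y,y',z$ such that (12) holds for both $(y,z)$ and $(y',z)$, and
$$x:=y'-y\quad\text{satisfies}\quad|x|_\infty\ge w(k).$$

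**Step 4: reflection.** Write $U\approx V$ if $(U-V-a)/\sigma(n)\to0$ in probability for some deterministic sequence $a$. This relation is preserved by measure-preserving maps of the noise. Moreover, if $U$ and $V$ are independent and $U+V\approx0$, then $U\approx0$, as one sees by conditioning on $V$.

Put $G=G_{(k,l]}$ and $h=\sum_{R\subset(k,l]}g_R$. By Lemma 8, $F\approx h+V$, where $V$ depends only on the noise outside $(k,l]$; the two blocks containing the endpoints are negligible. Also, $F+\log\mu_{k,l}(y,z)$ equals $G(y,z)$ plus a function of that outside noise. Thus (12) gives
$$G(y,z)\approx h\approx G(y+x,z).\tag{13}$$

Now reflect space-time through a point, by the map $(i,u)\mapsto(k+l-i,\ y+z-u)$. This preserves the law of the noise. It maps a path to a path with the same steps in reverse order. Up to negligible endpoint terms, it fixes $G(y,z)$ and sends $G(y+x,z)$ to $G(y,z-x)$. Hence $G(y,z)\approx G(y,z-x)$. Translating by $x$ and using (13), we get
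$$G(y+x,z+x)\approx G(y+x,z)\approx G(y,z).$$

It follows that $h$ is equivalent under $\approx$ to its translate by $x$. Hence $h\approx h'$, where the prime denotes evaluation at $X'=X(\cdot+3x)$. Both $h$ and $h'$ are centered, with fourth moments $O(\sigma(n)^4)$. Therefore
$$\sum_{R\subset(k,l]}\|g_R-g_R'\|^2=\|h-h'\|^2=o(\sigma(n)^2).$$

**Step 5: the contradiction.** Each of $(k,j]$ and $(j,l]$ contains a fixed positive fraction of all blocks. So Lemma 9 applies to the blocks of each, with $\phi\equiv3x$. With probability tending to one, the paths $\gamma$ and $\gamma'+3x$ meet on both sides of $j$.

These two paths see the same noise, so the exchange in Step 2 gives
$$\mathrm{TV}\big(\nu_j,\ \nu_j(\cdot-3x)\big)\to0.$$
But $\nu_j$ gives mass at least $1-c_1$ to a cube of radius $w(j)\le|x|_\infty$, and this cube is disjoint from its translate by $3x$. The distance is therefore at least $1-2c_1>1/2$. This contradiction proves part 2 of Theorem 5. ∎

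## VI. Conclusion

For Gaussian steps, the log-likelihood ratio has fluctuation exponent strictly below $1/2$, uniformly in the dimension and the signal strength. On the lattice, the gain over a linear variance bound exceeds every power of $\log t$. The proof uses neither exact solvability nor planarity.

The lattice argument loses the factor $\log\log t$ only through the union bound in Step 3 of Section V-D. Removing this loss remains open, as does the extension to the heterogeneous sensors of [1].

## Appendix

### A. Proofs for Section III

**Proof of Lemma 2.** Apply (2) and a union bound over polynomially many choices. Outside an event of probability $t^C\exp(-t^{0.1}/(8\beta^2))$, the following hold:

- $G_J(y,z)\le\mathbb EG_J(y,z)+\Delta/2$ for all intervals $J\subset I$ and all sites in the cube of radius $\rho t$;
- both $F$ and $\mathbb E_RF$ are at least $\mathbb EF-\Delta$.

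Summing over endpoints, and using $\mathbb EG_J\le f|J|$, we get
$$\log\max A_R+\log\max B_R\le\log\max A+\log\max B+f(|I|-|R|)+2\Delta.$$
So the conditional functional has $\kappa\le\kappa(F)+3\Delta$. The support conditions are inherited, and $\kappa_{|R|}\ge\kappa_{|I|}+10\Delta$. This proves part 1.

An inadmissible pair has $G_R(y,z)\le f|R|-\kappa_{|R|}+\Delta/2$. Its contribution to $e^F$ is therefore at most
$$\exp\big(\mathbb EF+\kappa(F)-\kappa_{|R|}+3\Delta\big)\le e^{F-6\Delta}.$$
Summing over pairs proves part 2. ∎

**Proof of Lemma 3.** Condition on the noise outside $R$. If the conditional functional is admissible, use the definitions of $v$ and $\Lambda$. On the complementary event $\mathcal B_R$, which is empty in Model G, use (2) and Lemma 2. This proves the first two bounds.

Order the intervals as $R_1,R_2,\dots$, and let $M_i$ be the conditional expectation of $F-\mathbb EF$ given the noise in the first $i$ of them. Then $M_i-M_{i-1}$ is the corresponding conditional expectation of $D_{R_i}F$. By Jensen's inequality,
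$$\mathbb Ee^{\theta M_i}\le\mathbb Ee^{\theta M_{i-1}+\theta D_{R_i}F}\le e^{\Lambda_{|R_i|}(\theta)}\mathbb Ee^{\theta M_{i-1}}+e^{\theta^2\beta^2|I|/2}\,\mathbb E\big[e^{\theta M_{i-1}};\mathcal B_{R_i}\big].$$
In Model L, the Cauchy–Schwarz inequality and (2) bound the last term by $\exp(\frac32t^{0.08}-\frac12t^{0.09})\le t^{-3}$. The first term is at least $1$, and there are at most $t$ intervals. Iterating gives the third bound. ∎

**Proof of Lemma 4.** Put $K_0=2^{30}$, $s_0=2^{-15}$, $u_0=s_0/2$ and $C_0=44s_0^{-3}$. Suppose first that
$$\Lambda_m(\pm s_0/\sigma(m))\le1.\tag{14}$$
For admissible $F$, the variable $Y=(F-\mathbb EF)/\sigma(m)$ then has $\mathbb EY^2\le1$ and $\mathbb Ee^{s_0|Y|}\le2e$. For $|u|\le u_0$, Taylor's formula gives
$$\mathbb Ee^{uY}\le1+\frac{u^2}2+\frac{|u|^3}6\,\mathbb E\big[|Y|^3e^{s_0|Y|/2}\big]\le1+\frac{u^2}2+C_0|u|^3.$$
This is the conclusion of the lemma at scale $m$.

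It remains to prove (14), which we do by induction on the scale. For $m<K_0m_0$ it follows from (2). For larger $m$, apply Lemma 3 with $K_0$ equal intervals, and the conclusion at scale $m/K_0$ with $|u|=s_0K_0^{-(1-\varepsilon)/2}$. Since $\varepsilon\le1/10$,
$$\Lambda_m(\pm s_0/\sigma(m))\le\tfrac12s_0^2K_0^\varepsilon+44K_0^{-0.35}+\delta\le1.\qquad∎$$

### B. Proofs for Sections IV and V

**Proof of Lemma 10.** For a dyadic interval $(a,a+\ell]$ with $\ell\ge2$, let $Y$ be the first coordinate of $\gamma_{a+\ell/2}-(\gamma_a+\gamma_{a+\ell})/2$. Take $\phi$ to be the tent of height $y$ on this interval. Then $\sum_k\nabla\gamma_k\cdot\nabla\phi_k=4yY/\ell$ and $\mathcal E(\phi)=4y^2/\ell$. By (8),
$$\mu(Y\ge y)\le\exp(F^\phi-F-2y^2/\ell).$$
The variables $F^\phi$ and $F$ have the same law, and $\operatorname{Var}F=O(\sigma(n)^2)$ by Lemma 8. Applying Chebyshev's inequality to the event $F^\phi-F>y^2/\ell$, and arguing likewise for $-Y$, gives
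$$\mathbb E\mu(|Y|\ge y)\le C\sigma(n)^2\ell^2/y^4.$$

Use $y=2^{-i/8}y_0$ on each of the $2^i$ intervals of length $2^{-i}n$. The total failure probability is at most $C\sigma(n)^2n^2/y_0^4$. This is below $1/4$ when $y_0$ is a large multiple of $\sqrt{n\sigma(n)}$. If no bound fails, successive midpoint interpolation shows that the first coordinate stays within $y_0\sum_{i\ge0}2^{-i/8}$ of its chord. ∎

**Proof of part 3 of Corollary 7.** For $F=\log Z_t$ the function $B$ is constant, so (8) holds without the condition $\phi_t=0$. Take $\phi_k=kye/t$, where $e$ is a unit vector. Then
$$\mu(\gamma_t\cdot e\ge y)\le\exp\big(F^\phi-F-y^2/(2t)\big).$$
By Theorem 6, $F^\phi-F=O(s_t)$ in probability. Hence $|\gamma_t|=O(\sqrt{ts_t})$ in probability. ∎

**Proof of Lemma 11.** Let $\mathsf H$ be the Shannon entropy of the path under $\mathbb E\mu$, and let $p<1$ be the largest step probability. For each fixed path, $\sum_kX_k(\gamma_k)$ is $\mathcal N(0,n)$. The mutual information between $\gamma$ and $X$ is at most $\mathsf H$. The entropy inequality therefore gives, for every $\lambda>0$,
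$$\lambda\,\mathbb E\int\sum_kX_k(\gamma_k)\,d\mu\le\mathsf H+\lambda^2n/2.$$

Now $F$ equals the $\mu$-average of $\log Q(\gamma)+\beta\sum_kX_k(\gamma_k)$ plus the entropy of $\mu$. The mean of this entropy is at most $\mathsf H$. Optimizing over $\lambda$ and using $f\ge0$, we obtain
$$\kappa(F)\ge n\log(1/p)-\beta\sqrt{2n\mathsf H}-\mathsf H.$$
Since $\kappa(F)\le\kappa_n=o(n)$, it follows that $\mathsf H\ge c_2n$ for some $c_2=c_2(P,\beta)>0$.

Suppose that the lemma fails for a given $c_1$. Then all but $2c_1n+1$ of the increments take a single value with probability at least $1-2c_1$. The increments range over a fixed finite set, and $\gamma_0$ has entropy $O(\log t)$. By subadditivity of entropy, $\mathsf H<c_2n$ if $c_1$ is small enough and $t$ is large. This is a contradiction. ∎
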